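\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,enumerate}

\def \a{{\mathfrak a}}
\def \Ad{\operatorname{Ad}}
\def \al{\alpha}
\def \bs{\backslash}
\def \C{{\mathbb C}}
\def \CA{{\cal A}}
\def \CB{{\cal B}}
\def \CF{{\cal F}}
\def \CK{{\cal K}}
\def \CO{{\cal O}}
\def \CP{{\cal P}}
\def \eps{\varepsilon}
\def \g{{\mathfrak g}}
\def \ga{\gamma}
\def \Ga{\Gamma}
\def \h{{\mathfrak h}}
\def \Ext{\operatorname{Ext}}
\def \Hom{\operatorname{Hom}}
\def \k{{\mathfrak k}}
\def \la{\lambda}
\def \m{{\mathfrak m}}
\def \n{{\mathfrak n}}
\def \p{{\mathfrak p}}
\def \pr{\operatorname{pr}}
\def \prf{\noindent{\bf Proof: }}
\def \Q{{\mathbb Q}}
\def \qed{\hfill$\square$\par\bigskip}
\def \R{{\mathbb R}}
\def \Re{\operatorname{Re}}
\def \RH{{\rm H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\pagestyle{myheadings} \markright{BOREL'S CONJECTURE FOR ARBITRARY LATTICES}

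\title{Borel's conjecture for arbitrary lattices\\ and higher order cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
Automorphic forms are shown to compute the cohomology of every lattice in a semisimple Lie group, with coefficients in any finite dimensional representation of polynomial growth.
This extends Franke's theorem and proves Deitmar's higher order Borel conjecture.
The proof uses neither the spectral decomposition nor the analytic continuation of Eisenstein series.

\tableofcontents

\newpage
\section*{Introduction}

An automorphic form of higher order is a function killed by a power of the augmentation ideal of a discrete group.
Eisenstein series twisted by modular symbols are examples \cite{CDO,Gold}.
For Fuchsian groups, the holomorphic cusp forms of higher order are classified in \cite{DS}, and Maass forms of higher order are studied in \cite{BD}.
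Deitmar \cite{D1} introduced the corresponding cohomology groups $\RH_q^p$ and related them to cusp forms by an Eichler-Shimura map.

For general groups, the place of the Eichler-Shimura theorem is taken by Borel's conjecture that cohomology can be computed from automorphic forms.
After work in rank one by Harder \cite{Harder} and Casselman \cite{Cass}, Franke \cite{Franke} proved this for congruence subgroups and algebraic coefficients.
His proof rests on Langlands' spectral decomposition.
Deitmar conjectured that the same holds in every order, see \cite[Conjecture 4.1]{D2} and \cite{D3}.
He extended Borel's regularization theorem to higher order and analyzed the cocompact case.
The conjecture for other discrete groups and coefficients is discussed in \cite[Section 7.3]{Olb}.

Here we prove Borel's conjecture for all lattices and all coefficients of polynomial growth.
Let $G$ be a connected semisimple Lie group with finite center, and let $\Ga\subset G$ be any lattice.
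Let $E$ be a finite dimensional representation of $\Ga$ on which the operator norm of $\ga$ is at most polynomial in $\|\ga\|$.
It need not be unitary or semisimple, and it need not extend to $G$.
Let $\CA(\Ga,E)$ be the space of $E$-valued automorphic forms.
We show in Theorem \ref{borel} that
$$
\RH^p_{\g,K}(\CA(\Ga,E)\otimes F)\ \cong\ \RH^p(\Ga,E\otimes F)
$$
for every finite dimensional representation $F$ of $G$, and in Theorem \ref{exact} that $\CA(\Ga,E)$ is an exact functor of $E$.
The growth condition cannot be dropped.
Unipotent $E$ give the higher order Borel conjecture.
They also give the surjectivity of the order lowering map on automorphic forms, for every lattice and in every order (Theorem \ref{higher}).

These results come from Theorem \ref{van}, which says that the functions of uniform moderate growth have no higher local cohomology over the center of the enveloping algebra.
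For non-unitary $E$ there is no spectral decomposition from which to start.
Instead we let the infinitesimal character vary and, for a fixed $K$-type, consider the set $Y$ of characters where the vanishing fails.
Fredholm theory shows that $Y$ is a complex analytic set.
Absolutely convergent Eisenstein series and induction on the rank show that the real part is bounded on $Y$, so $Y$ is discrete by the maximum principle.
The acyclicity lemma of commutative algebra shows that $Y$ has no isolated points.
So $Y$ is empty.

The reduction of Borel's conjecture to such a vanishing theorem is due to Franke, as is the comparison of weighted spaces through constant terms.
The use of Fredholm theory to pass from the range of absolute convergence to all parameters follows Bernstein and Lapid \cite{BL}.
The wish to make Franke's work independent of the residue calculus is also expressed by Hegde \cite{Hegde}, who treats the simplest case of Franke's companion theorem on the span of Eisenstein series.
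That theorem is not considered here.

We first collect the algebra, and then describe the weighted spaces attached to a lattice.
In the third section we prove the vanishing theorem, and in the last we apply it to cohomology.

\section{Local cohomology}

Let $R=\C[z_1,\dots,z_r]$, and let $I_\la$ be the maximal ideal of a point $\la\in\C^r$.
The \emph{local cohomology} of an $R$-module $W$ is
$$
\RH^j_\la(W)=\varinjlim_n\Ext^j_R(R/I_\la^n,W).
$$
So $\RH^0_\la(W)$ is the generalized $\la$-eigenspace.
We call $W$ \emph{$\la$-acyclic} if $\RH_\la^j(W)=0$ for all $j\ge 1$.
The same definitions apply to a character of any finitely generated commutative algebra.
The \emph{Koszul complex} $\CK(\la,W)$ has the terms $\CK^j(W)=W\otimes\bigwedge^j\C^r$ and the differential
$$
d(\la)=\sum_{i=1}^r(z_i-\la_i)\otimes e_i\wedge.
$$
We use the following standard facts, see \cite{24}.
\begin{enumerate}[(L1)]
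\item Local cohomology has long exact sequences and commutes with direct limits.
A union of finite dimensional submodules is $\la$-acyclic for every $\la$.
\item One has $\RH_\la^\bullet(W)=0$ if and only if $\CK(\la,W)$ is exact.
This holds if an element of $I_\la$ acts bijectively on $W$.
\item If $R'\to R''$ is a finite homomorphism of such algebras and $W$ is an $R''$-module, then $\RH^j_{\la'}(W)=\bigoplus\RH^j_{\la''}(W)$, the sum being over the characters $\la''$ above $\la'$.
\end{enumerate}

By a \emph{Banach family} $B$ we mean Banach spaces $B^0,\dots,B^r$ with bounded differentials $d(\la):B^j\to B^{j+1}$ which are affine functions of $\la\in\C^r$.
We write $B(\la)$ for the complex at $\la$.
The next lemma is known, see \cite[Section 9.4]{EP}, and we include the short proof.

\begin{lemma}[Finite model]\label{model}
Let $B$ be a Banach family such that $B(\la_0)$ has finite dimensional cohomology.
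Then there are finite dimensional spaces $L^0,\dots,L^r$ and, for $\la$ near $\la_0$, differentials $u(\la)$ on $L$ and quasi-isomorphisms $i(\la):(L,u(\la))\to B(\la)$, both holomorphic in $\la$.
\end{lemma}

\prf
Assume $\la_0=0$ and write $d_0=d(0)$.
Put $L^j=\RH^j(B(0))$, and let $i_0:L\to B$ be a linear choice of cocycles.
By the open mapping theorem, every cocycle $y$ can be written as $i_0l-d_0b$ with $\|l\|+\|b\|\le C\|y\|$.

We construct the homogeneous terms $i_n,u_n$ of the power series $i,u$, starting with $u_0=0$.
Suppose the terms of degree $<n$ are chosen so that $e=di-iu$ has no terms of degree $<n$.
The identity $de+eu=-iu^2$ shows that $u^2$ has no such terms either, and that $d_0e_n=-i_0(u^2)_n$.
As the image of $i_0$ contains no non-zero coboundary, $d_0e_n=0$.
So we can solve $e_n=i_0u_n-d_0i_n$, which removes the term $e_n$.
If $a_n$ is the sum of the norms of the coefficients of $i_n$ and $u_n$, we can achieve
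$$
a_n\le C'\Big(a_{n-1}+\sum_{0<k<n}a_ka_{n-k}\Big).
$$
Hence $a_n$ grows at most exponentially and the series converge near $0$.
They satisfy $di=iu$ and $u^2=0$.
The cone of $i(\la)$ is exact at $\la=0$.
It stays exact nearby, since exactness of a finite complex of Banach spaces is stable under small perturbations \cite[Section 2]{Taylor}.
\qed

\begin{proposition}\label{analytic}
Let $W$ be an $R$-module and $B$ a Banach family.
Suppose there are linear maps $\CK^j(W)\to B^j$ which give a quasi-isomorphism $\CK(\la,W)\to B(\la)$ for every $\la$, and that $B(\la_0)$ has finite dimensional cohomology.
Let $Y$ be the set of all $\la$ for which $W$ is not $\la$-acyclic.
Then $Y$ is a closed analytic set in a neighborhood of $\la_0$, and $\la_0$ is not an isolated point of $Y$.
\end{proposition}

\prf
View the complex $L$ of Lemma \ref{model} as a complex of free modules over the sheaf $\CO$ of holomorphic functions near $\la_0$.
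Let $\CF_j$ be the $j$-th homology sheaf of the dual complex $L^\vee$.
It is coherent.

Fix $\la$ near $\la_0$, and let $X$ be an $\CO_\la$-module of finite length.
Substituting the operators $z_i$ on $X$ for the coordinates of the parameter, we get maps of complexes
$$
\CK(W)\otimes X\ \to\ B\otimes X\ \leftarrow\ L\otimes X.
$$
All three complexes are exact functors of $X$.
The maps are quasi-isomorphisms for $X=\C$, and hence for every $X$.
For $X=(R/I_\la^n)^*$, the left hand side is the Koszul complex of the commutators with the $z_i$ on $\Hom_\C(R/I_\la^n,W)$, which computes $\Ext_R^\bullet(R/I_\la^n,W)$.
The union of these $X$ is the injective hull $X_\infty$ of the residue field of $\CO_\la$.
Therefore
$$
\RH_\la^j(W)\ \cong\ \RH^j\big(\Hom_{\CO_\la}(L_\la^\vee,X_\infty)\big)\ \cong\ \Hom_{\CO_\la}(\CF_{j,\la},X_\infty).
$$
So near $\la_0$ the set $Y$ is the union of the supports of $\CF_1,\dots,\CF_r$.

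If $\la_0$ were isolated in $Y$, the stalks of these sheaves at $\la_0$ would have finite length.
The acyclicity lemma of Peskine and Szpiro \cite[Lemme I.1.8]{PS} says that a complex $0\to F_r\to\dots\to F_0$ of finite free modules over a noetherian local ring of depth $r$ is exact in positive degrees, provided its homology in these degrees has finite length.
So the stalks would vanish, contradicting $\la_0\in Y$.
\qed

\section{Lattices}

For the induction we need Levi subgroups, so let $G$ be a reductive Lie group of Harish-Chandra's class.
Let $K$ be a maximal compact subgroup and $\g=\k\oplus\p$ the Cartan decomposition.
Fix an invariant form on $\g$ which is positive on $\p$, negative on $\k$, and makes the two orthogonal.
Put $\|g\|=\exp{\rm dist}(K,gK)$.
The enveloping algebra $U(\g)$ acts on functions by right derivatives, and $Z=Z(\g)$ is its center.

Let $\Ga\subset G$ be a lattice.
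We call the pair $(G,\Ga)$ \emph{standard} if, up to finite coverings of the identity component and commensurability, it is a product of pairs of the following kinds:
\begin{itemize}
\item cocompact lattices,
\item arithmetic lattices in the real points of reductive $\Q$-groups,
\item lattices in simple groups of real rank one.
\end{itemize}
By the arithmeticity theorem \cite{Marg}, every lattice in a connected semisimple group with finite center and no compact factors is standard.
From now on $(G,\Ga)$ is a standard pair.
We return to compact factors in Section \ref{sec:borel}.

A parabolic subgroup $P$ with unipotent radical $N$ is \emph{rational} if $\Ga_N=\Ga\cap N$ is a lattice in $N$.
Let $P=NAM$ be its rational Langlands decomposition, with $A$ and $M$ stable under the Cartan involution.
Then $\Ga_P=\Ga\cap P$ lies in $NM$.
If $\Ga_M$ is its projection to $M$, then $(M,\Ga_M)$ is standard.

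The letter $Q$ always denotes a minimal rational parabolic subgroup.
The Lie algebras of the groups $A_Q$ are canonically identified with one space $\a$.
The set $\Delta$ of simple roots is a basis of $\a^*$, and its cardinality is the \emph{rank} of $(G,\Ga)$.
Let $(H_\beta)_{\beta\in\Delta}$ be the dual basis and $\rho$ half the sum of the positive roots, with multiplicities.
A rational parabolic $P$ is \emph{of type} $\al\in\Delta$ if $A$ consists of the elements $a_t=\exp(tH_\al)$.
The space $\a_M$ for $(M,\Ga_M)$ is then the orthogonal complement of $H_\al$, and its simple roots are the $\beta\ne\al$.

Constants implied by $\ll$ and $\asymp$ are independent of the variable $g\in G$, but may depend on all other data.

\subsection{Weights}

Let $H_Q:G\to\a$ be the logarithm of the $A_Q$-part in $G=N_QA_QM_QK$.
We add constants so that $H_{\ga Q\ga^{-1}}(\ga g)=H_Q(g)$ for $\ga\in\Ga$.
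The derivatives of $H_Q$ of positive order are bounded uniformly in $Q$, and $|H_Q(gy)-H_Q(g)|\le\log\|y\|$.
We say that $Q$ is \emph{reduced} at $g$ if $\beta(H_Q(g))\ge -c_0$ for all $\beta\in\Delta$.
Here $c_0$ is a large constant, which we are free to increase.
A weight $\mu\in\a^*$ is \emph{large} if $\mu-2\rho$ is strictly dominant.

We take the following from reduction theory, see \cite{Borel69} for arithmetic groups, \cite{GR} for rank one, and \cite[Chapters 2 and 4]{Lang}.
\begin{enumerate}[(R1)]
\item There are finitely many $\Ga$-classes of rational parabolic subgroups.
At every $g$ some $Q$ is reduced.
Modulo $\Ga_Q$, every $g$ lies in $\omega\exp(H_Q(g))K$ for a fixed compact set $\omega\subset Q$.
\item For $\al\in\Delta$ there is a positive multiple $\varpi_\al$ of the fundamental weight with the following property.
If $Q$ is reduced at $g$ and $P\supset Q$ is of type $\al$, then, uniformly in $Q'\not\subset P$,
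$$
\varpi_\al(H_{Q'}(g))\le(\varpi_\al-\al)(H_Q(g))+O(1).
$$
\item (Godement's estimate) For large $\mu$, the series
$$
w_\mu(g)=\sum_{Q'}e^{\mu(H_{Q'}(g))}
$$
converges, and $w_\mu(g)\asymp e^{\mu(H_Q(g))}$ if $Q$ is reduced at $g$.
\end{enumerate}
In the arithmetic case, (R2) compares lengths of lattice vectors in a fundamental representation.
In rank one it expresses the disjointness of horoballs.
For (R3), a comparison of volumes shows that $H_{Q'}(g)$ lies in the unit ball around $H$ for $O(e^{2\rho(H_Q(g)-H)})$ groups $Q'$.
One then sums over the cone where $\varpi_\al(H-H_Q(g))\le O(1)$ for all $\al$.
In rank zero we have $w_0=1$.

For $P$ of type $\al$, let $w^P_\mu$ be the part of the series $w_\mu$ with $Q'\subset P$.
It is invariant under $\Ga_PN$, and $w_\mu$ is the sum of the $w_\mu^P$ over all $P$ of type $\al$.
Writing $w^M_\mu$ for the series attached to $(M,\Ga_M)$ and $\mu|_{\a_M}$, we have
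\begin{equation}\label{wP}
w^P_\mu(a_tg)=e^{t\mu(H_\al)}w_\mu^P(g),\qquad w_\mu^P(mk)\asymp w^M_\mu(m).
\end{equation}
Fix a weight $\eta$ such that $\eta+\al$ and $\eta-\varpi_\al$ are large for all $\al$, and put
$$
x_P=\log\big(w^P_{\eta+\al}/w^P_\eta\big).
$$
This function measures the depth in the cusp $P$.
It satisfies $x_P(a_tg)=x_P(g)+t$, and its derivatives of positive order are bounded.

\begin{lemma}\label{weights}
Let $P$ be of type $\al$, let $\mu$ be large and $T\ge0$.
\begin{enumerate}[\rm (a)]
\item If $\mu+T\al$ is large, then $w^P_{\mu+T\al}\asymp e^{Tx_P}w^P_\mu$.
\item If $x_P(g)\ge 0$, then some $Q\subset P$ is reduced at $g$.
Further, $\al(H_Q(g))=x_P(g)+O(1)$ and $w_\mu(g)\asymp w_\mu^P(g)$.
\item If $\mu-T\varpi_\al$ is large, then $w_\mu-w_\mu^P\ll e^{-Tx_P}w_\mu$ where $x_P\ge0$.
\item The number of $P$ of type $\al$ with $x_P(g)\ge0$ is bounded.
There is $x_0>1$ such that this number is one if $x_P(g)>x_0$ for some $P$ of type $\al$.
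On the set where there is no such $P$, one has $w_{\mu+T\al}\asymp w_\mu$, provided $\mu+T\al$ is large.
\end{enumerate}
\end{lemma}

\prf
By (R1) for $M$ there is $Q\subset P$ with $\beta(H_Q(g))$ bounded below for all $\beta\ne\al$.
For any such $Q$, (R3) for $M$ gives $w^P_\mu(g)\asymp e^{\mu(H_Q(g))}$, and so $x_P(g)=\al(H_Q(g))+O(1)$.
This implies (a), (b) and the last assertion of (d).
By (R2),
$$
w_\mu(g)-w_\mu^P(g)\ \ll\ e^{T(\varpi_\al-\al)(H_Q(g))}\,w_{\mu-T\varpi_\al}(g),
$$
which gives (c).
By (b), each $P$ with $x_P(g)\ge 0$ contributes at least a fixed proportion of $w_\eta(g)$.
Together with (c) for $\mu=\eta$ and $T=1$, this gives the rest of (d).
\qed

\subsection{Metrics}

Let $S$ be a closed subgroup of $G$ and $E$ a finite dimensional complex representation of $S$.
An \emph{admissible metric} is a smooth family of positive hermitian forms $h_g(e)=|e|_g^2$ on $E$, for $g\in G$, such that
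$$
h_{sgk}(se)=h_g(e),\qquad |(Dh)_g(e)|\le C_D\,h_g(e)
$$
for $s\in S$, $k\in K$ and $D\in U(\g)$.
Integrating along geodesics, we find $c\ge0$ with
\begin{equation}\label{lip}
|e|_{gy}\le\|y\|^c\,|e|_g.
\end{equation}
Let $w$ be a positive function on $S\bs G/K$.
We write $C(S,E,w)$ for the $(\g,K)$-module of all smooth, right $K$-finite $f:G\to E$ such that
\begin{itemize}
\item $f(sg)=sf(g)$ for $s\in S$,
\item $|Df(g)|_g\ll w(g)$ for every $D\in U(\g)$.
\end{itemize}
A representation $E$ of $\Ga$ has \emph{polynomial growth} if the operator norm of $\ga$ is $O(\|\ga\|^b)$ for some $b$.

\begin{lemma}\label{metric}
\begin{enumerate}[\rm (a)]
\item A representation of $\Ga$ has an admissible metric if and only if it has polynomial growth.
\item Let $0\to E'\to E\to E''\to 0$ be an exact sequence of representations of $S$.
An admissible metric on $E$ induces admissible metrics on $E'$ and $E''$, and the sequence
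$$
0\to C(S,E',w)\to C(S,E,w)\to C(S,E'',w)\to 0
$$
is exact.
\end{enumerate}
\end{lemma}

\prf
(a) Given a metric, we have $|\ga e|_1=|e|_{\ga^{-1}}\le\|\ga\|^c|e|_1$.
Conversely, let $\ell$ be the right convolution of $\|\cdot\|$ with a non-zero, non-negative, $K$-biinvariant test function.
Then $\ell(g)\asymp\|g\|$ and $|D\ell|\ll\ell$.
For a fixed hermitian norm on $E$ and large $b$, we can take
$$
h_g(e)=\sum_{\ga\in\Ga}|\ga e|^2\,\ell(\ga g)^{-b}.
$$

(b) Fix $g_0$ and an $h_{g_0}$-orthonormal basis adapted to $E'$.
The derivatives of the matrix of $h_g$ at $g_0$ are bounded independently of $g_0$.
The quotient metric and the $h_g$-orthogonal section $\sigma_g:E''\to E$ are fixed smooth functions of this matrix, so their derivatives are bounded as well.
Hence the quotient metric is admissible, and $g\mapsto\sigma_gf(g)$ lifts a given $f\in C(S,E'',w)$.
\qed

Now let $E$ be a representation of $\Ga$ with an admissible metric $h$.
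For large $\mu$ put
$$
V_\mu=C(\Ga,E,w_\mu).
$$
By (R3), these spaces increase with the coordinates $\mu(H_\beta)$.
Let $V=V(\Ga,E)$ be their union.
By (R1) and (\ref{lip}), it is the space of $K$-finite equivariant functions of \emph{uniform moderate growth}.
This means that $|Df(g)|\ll\|g\|^b$ for a fixed norm on $E$, with $b$ independent of $D$.

An \emph{automorphic form} is a smooth equivariant function $G\to E$ which is $K$-finite, $Z$-finite and $O(\|g\|^b)$ for some $b$.
It equals its own convolution with some test function \cite[Theorem 1]{HC}, and so it lies in $V$.
The space of automorphic forms therefore is
\begin{equation}\label{A}
\CA(\Ga,E)=\bigoplus_{\la}\RH^0_\la(V),
\end{equation}
where $\la$ runs over the characters of $Z$.

\subsection{Constant terms}

Let $P=NAM$ be of type $\al$.
Let $E^P$ be the largest subspace of $E$ on which $\Ga_N$ acts unipotently.
A nilpotent group has no cohomology in a non-trivial irreducible finite dimensional representation.
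So $E^P$ has a unique $\Ga_N$-stable complement, and the two have no common composition factor.
Hence the projection $\pr:E\to E^P$ lies in the algebra ${\mathfrak A}$ spanned by the operators $\ga\in\Ga_N$.

The action of $\Ga_N$ on $E^P$ extends uniquely to a unipotent action of $N$, so that $E^P$ is a representation of $\Ga_PN$.
As $\Ga_N$ is Zariski dense in $N$, the operators $n\circ\pr$ also lie in $\mathfrak A$.
The \emph{constant term} of $f\in V$ is the $\Ga_PN$-equivariant function
$$
f_P(g)=\int_{\Ga_N\bs N}n^{-1}\pr f(ng)\,dn,
$$
where the measure has total mass one.

\begin{lemma}\label{const}
\begin{enumerate}[\rm (a)]
\item The representation $E^P$ of $\Ga_PN$ has an admissible metric $h^P$ with $h\ll h^P$ on $G$, and $h\asymp h^P$ where $x_P\ge0$.
\item Let $f\in V_\mu$, $D\in U(\g)$ and $l\ge1$.
Where $x_P\ge 0$, one has
$$
|D(f-f_P)(g)|_g\ \ll\ e^{-l x_P(g)}\,w_\mu(g).
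$$
\end{enumerate}
\end{lemma}

\prf
Let $x_P(g)\ge0$.
The assertions are invariant under $\Ga_P$.
So by Lemma \ref{weights} (b) we may assume $g\in\omega\exp(H_Q(g))K$, where $Q\subset P$ is reduced at $g$ and is one of finitely many groups.
Every root in $\n$ is $\al$ plus a sum of simple roots.
Therefore
\begin{equation}\label{contract}
|\Ad(g^{-1})X|\ll e^{-x_P(g)}|X|,\qquad X\in\n.
\end{equation}
For $n$ in a compact subset of $N$ we infer $h_{ng}\asymp h_g$ and $w_\mu(ng)\asymp w_\mu(g)$.
As $|\ga e|_g=|e|_{\ga^{-1}g}$, the $h_g$-operator norm of each $\ga\in\Ga_N$ is bounded independently of $g$.
The same then holds uniformly on bounded subsets of the finite dimensional algebra $\mathfrak A$.

(a) The metric $\tilde h_g(e)=\int_{\Ga_N\bs N}h_{ng}(ne)\,dn$ on $E^P$ is admissible, and by the above, $\tilde h\asymp h$ where $x_P\ge0$.
If $g=pk$ with $p\in P$ and $x_P(g)=-t<0$, then $x_P$ vanishes at $g\,k^{-1}a_tk$.
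So (\ref{lip}) gives $h_g\ll e^{bt}\tilde h_g$ for some $b$, and we can take $h^P=(1+e^{-bx_P})\tilde h$.

(b) Let $\omega_N\subset N$ be compact with $\Ga_N\omega_N=N$ and $1\in\omega_N$.
Let $E_0$ be any finite dimensional $\Ga_N$-module with a fixed norm.
For a smooth equivariant $\Phi:N\to E_0$ put $\Phi_N(n)=n\int y^{-1}\pr\Phi(y)\,dy$.
Let $X^I$ run over the monomials of degree $l\ge\dim E_0$ in a basis of $\n$, acting by right derivatives.
We claim
\begin{equation}\label{poinc}
\sup_{\omega_N}|\Phi-\Phi_N|\ \le\ C\max_I\sup_{\omega_N}|X^I\Phi|.
\end{equation}
Note that $X^I\Phi_N=0$.
If the claim fails, there are $\Phi_k$ of norm one with $(\Phi_k)_N=0$ and $X^I\Phi_k\to0$.
By interpolation on the compact manifold $\Ga_N\bs N$, the derivatives of lower order are bounded.
So a subsequence converges to some $\Phi\ne0$ with $\Phi_N=0$ and $X^I\Phi=0$ for all $I$.
The right translates of $\Phi$ then span a finite dimensional unipotent $N$-module.
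Evaluation at $1$ is a $\Ga_N$-map from this module to the unipotent part of $E_0$, and hence an $N$-map.
So $\Phi(n)=n\Phi(1)=\Phi_N(n)$, a contradiction.

To get uniformity in $g$, we apply (\ref{poinc}) to the fixed module $E_0={\mathfrak A}^*$, with the action $(\ga\varphi)(a)=\varphi(a\ga)$.
Let $\psi$ be a linear form on $E$ of $h_g$-norm one.
The map $j:E\to{\mathfrak A}^*$ given by $j(e)(a)=\psi(ae)$ is equivariant, and $|j(e)|\ll|e|_g$ uniformly in $\psi$.
Put $\Phi(n)=j(f(ng))$.
By (\ref{contract}), the right hand side of (\ref{poinc}) is $\ll e^{-lx_P(g)}w_\mu(g)$.
Further, $\Phi_N(1)=j(f_P(g))$ and $j(e)(1)=\psi(e)$.
This proves (b) for $D=1$ and all large $l$.
For general $D$ apply this to $Df$.
\qed

Let $\mu$ and $\mu'=\mu+T\al$ be large, where $T>0$.
Using the metric $h^P$ we define
$$
U^P_\mu=C(\Ga_PN,E^P,w^P_\mu),\qquad U^P_{\mu,\mu'}=C(\Ga_PN,E^P,w^P_\mu+w^P_{\mu'}).
$$
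Since $h\ll h^P$, the Eisenstein series
$$
\Theta u(g)=\sum_{\ga\in\Ga_P\bs\Ga}\ga^{-1}u(\ga g)
$$
converges absolutely with all derivatives.
It defines $(\g,K)$-maps $U^P_\mu\to V_\mu$ and $U^P_{\mu,\mu'}\to V_{\mu'}$.
Let $\CP_\al$ be a set of representatives for the $\Ga$-classes of parabolics of type $\al$.

\begin{proposition}\label{seq}
If $\mu$, $\mu'$ and $\mu'-T\varpi_\al$ are large, then the sequence
$$
0\to\bigoplus_{P\in\CP_\al}U^P_\mu\to V_\mu\oplus\bigoplus_{P\in\CP_\al}U^P_{\mu,\mu'}\to V_{\mu'}\to0,
$$
with the maps $u\mapsto(-\Theta u,u)$ and $(v,u)\mapsto v+\Theta u$, is exact.
\end{proposition}

\prf
We use Lemma \ref{weights} throughout, and all estimates include derivatives.
Let $u=(u^P)$ satisfy $\Theta u\in V_\mu$.
Where $x_P\le 0$ we have $w^P_{\mu'}\ll w^P_\mu$.
Where $x_P\ge 0$, the difference $\Theta u-u^P$ is bounded by a multiple of
$$
w_\mu+(w_{\mu'}-w^P_{\mu'})\ \ll\ w_\mu\ \asymp\ w_\mu^P,
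$$
and $h\asymp h^P$.
So $u^P\in U^P_\mu$, which is the exactness in the middle.

For the surjectivity let $f\in V_{\mu'}$.
Let $\chi$ be a smooth function on $\R$ which is $0$ for $x\le 1/2$ and $1$ for $x\ge1$.
Put $\chi_P=\chi\circ x_P$, and let $\chi_\al$ be the sum of $\chi_P$ over all $P$ of type $\al$.
By Lemma \ref{const}, $\chi_Pf_P$ lies in $U^P_{\mu,\mu'}$.
We have
$$
f-\sum_{P\in\CP_\al}\Theta(\chi_Pf_P)=(1-\chi_\al)f+\sum_{P\in\CP_\al}\Theta\big(\chi_P(f-f_P)\big).
$$
The function $\chi_P(f-f_P)$ is $\ll e^{-Tx_P}w^P_{\mu'}\asymp w^P_\mu$, so the last sum lies in $V_\mu$.
By Lemma \ref{weights} (d), the function $1-\chi_\al$ has bounded derivatives, and $w_{\mu'}\asymp w_\mu$ on its support.
So $(1-\chi_\al)f$ lies in $V_\mu$, too.
\qed

\section{The vanishing theorem}

For a rational parabolic $P=NAM$, let $p_P:Z(\g)\to Z(\m\oplus\a_P)$ be the homomorphism with $z-p_P(z)\in\n U(\g)$, where $\a_P$ is the Lie algebra of $A$.
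These maps are injective and finite, and they are transitive in $P$.
For a character $\la$ of $Z$ put
$$
\Xi(\la)=\{\Re\la'|_\a\ :\ \la'\mbox{ is a character of }Z(\m_Q\oplus\a),\ \la'\circ p_Q=\la\}.
$$
This subset of $\a^*$ is non-empty, and its cardinality is at most the order $w$ of the Weyl group of $\g_\C$.
The \emph{walls} of $\la$ are the hyperplanes $\mu(H_\beta)=\xi(H_\beta)$ in $\a^*$, for $\xi\in\Xi(\la)$ and $\beta\in\Delta$.
We call a weight $\mu$
\begin{itemize}
\item \emph{$C$-dominant} if $\langle\mu,\beta\rangle>C$ for all $\beta\in\Delta$,
\item \emph{$C$-regular} for $\la$ if $|(\mu-\xi)(H_\beta)|>C$ for all $\beta\in\Delta$ and $\xi\in\Xi(\la)$.
\end{itemize}
Any weight can be made $C$-regular by changing each coordinate $\mu(H_\beta)$ by less than $2wC+1$.
Note that this bound does not depend on $\la$.

\begin{theorem}\label{van}
Let $(G,\Ga)$ be a standard pair and $E$ a representation of $\Ga$ with an admissible metric.
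\begin{enumerate}[\rm (a)]
\item The module $V(\Ga,E)$ is $\la$-acyclic for every character $\la$ of $Z$.
\item There is a constant $C$ such that, for every $\la$, the module $V_\mu$ is $\la$-acyclic whenever $\mu$ is $C$-dominant and $C$-regular for $\la$.
\end{enumerate}
\end{theorem}

The proof is by induction on the rank and occupies this section.
So we assume the theorem for all standard pairs of smaller rank.
In rank zero nothing is assumed, $V_0=V$, and Section \ref{sec:walls} is vacuous.

\subsection{Change of weight}\label{sec:walls}

\begin{lemma}\label{levi}
There is a constant $C_1$, independent of $\la$, with the following property.
Let $P\in\CP_\al$, and let $\mu$ and $\mu'=\mu+T\al$, with $T>0$, be $C_1$-dominant and $C_1$-regular for $\la$.
Then $\RH_\la^\bullet(U^P_\mu)=0$, and $U^P_{\mu,\mu'}$ is $\la$-acyclic.
If no wall separates $\mu$ from $\mu'$, then $\RH_\la^\bullet(U^P_{\mu,\mu'})=0$.
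\end{lemma}

\prf
Filter $E^P$ by the kernels of the powers of $\n$.
By Lemma \ref{metric} (b) and (L1), we may replace $E^P$ by one of the quotients $E'$ of this filtration, with the induced metric $h'$.
Write $U_\mu$ and $U$ for the resulting spaces in place of $U^P_\mu$ and $U^P_{\mu,\mu'}$.

Now $N$ acts trivially on $E'$, so the functions and the metric are left $N$-invariant.
For $g\in PK$ with $K$-part $k$, the elements $a_tg$ and $g\,k^{-1}a_tk$ agree modulo $N$.
So there is $c$, depending only on $h'$, with
\begin{equation}\label{At}
e^{-c|t|}\,|e|_g\le|e|_{a_tg}\le e^{c|t|}\,|e|_g.
\end{equation}
The algebra $Z(\m)[H_\al]$ acts on $U_\mu$ and $U$ by differentiating $f(nyk)$ in $y\in MA$.
This action commutes with $(\g,K)$, and $Z$ acts through $p_P$.
By (L3) it suffices to consider a character $(\nu,s)$ of $Z(\m)[H_\al]$ above $\la$.

By transitivity, each $\xi^M\in\Xi(\nu)$ extends to an element $\xi\in\Xi(\la)$ with $\xi(H_\al)=\Re s$.
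Take $C_1>c$.
Then $\Re s$ has distance more than $c$ from both $\mu(H_\al)$ and $\mu'(H_\al)$.
By (\ref{wP}) and (\ref{At}), one of the two integrals
$$
\int_0^\infty e^{st}f(a_{-t}g)\,dt,\qquad -\int_0^\infty e^{-st}f(a_tg)\,dt
$$
converges on $U_\mu$ and inverts $H_\al-s$.
So $\RH^\bullet_{(\nu,s)}(U_\mu)=0$ by (L2).
The same argument applies to $U_{\mu'}$, and it applies to $U$ unless
\begin{equation}\label{between}
\mu(H_\al)+c<\Re s<\mu'(H_\al)-c.
\end{equation}
This proves the first and the last assertion.

Assume (\ref{between}).
The decomposition $f=(1-\chi_P)f+\chi_Pf$ shows that $U=U_\mu+U_{\mu'}$.
Hence $H_\al-s$ is surjective on $U$.
Let $W_k$ be the kernel of $(H_\al-s)^k$ on $U$.
Then $W_{k+1}/W_k\cong W_1$, and $H_\al-s$ is bijective on $U/\bigcup_kW_k$.
By (L1)--(L3) it remains to show that $W_1$ is $\nu$-acyclic as a $Z(\m)$-module.

Let $\mu_*$ be the point of the segment from $\mu$ to $\mu'$ with $\mu_*(H_\al)=\Re s$.
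Equip the $\Ga_M$-module $E'$ with the metric
$$
h^M_m=h'_{a_{-x_P(m)}m}.
$$
It is admissible, as $x_P$ has bounded derivatives, and it does not depend on $\la,\mu,\mu'$.
The elements of $W_1$ satisfy $f(a_tg)=e^{st}f(g)$.
For such a function, (\ref{At}) and (\ref{between}) show that the estimates defining $U$ hold everywhere as soon as they hold on the hypersurface $x_P=0$.
There $w^P_\mu\asymp w^P_{\mu'}\asymp w^P_{\mu_*}$.
Since $w^P_{\mu_*}$ transforms under $a_t$ by $|e^{st}|$, the estimates amount to
$$
h^M_m\big(Df(mk)\big)^{1/2}\ \ll\ w^M_{\mu_*}(m),\qquad D\in U(\g).
$$
As $\g=\n+\R H_\al+\m+\k$ and $f$ is $K$-finite, it is enough to ask this for the $U(\m)$-derivatives of the functions $m\mapsto f(mk)$.
So $W_1$ is the space of $K$-finite vectors in the representation induced from $K\cap M$ to $K$ by
$$
V^M_{\mu_*}=C(\Ga_M,E',w^M_{\mu_*}).
$$
As a $Z(\m)$-module, it is a direct sum of direct summands of $V^M_{\mu_*}$.

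The restriction of $\mu_*$ to $\a_M$ is $C_1$-dominant.
The dual basis of $\a_M$ consists of the projections $H_\beta^M\in H_\beta+\R H_\al$, for $\beta\ne\al$.
For $\xi^M$ and $\xi$ as above, $\mu_*-\xi$ vanishes on $H_\al$, so that
$$
(\mu_*-\xi^M)(H^M_\beta)=(\mu_*-\xi)(H_\beta)=(\mu-\xi)(H_\beta).
$$
Hence the restriction of $\mu_*$ is also $C_1$-regular for $\nu$.
Only finitely many $(M,\Ga_M,E',h^M)$ occur.
If $C_1$ exceeds the constants which Theorem \ref{van} (b) provides for them, then $V^M_{\mu_*}$ is $\nu$-acyclic.
\qed

\begin{proposition}\label{cross}
There is a constant $C$ such that the following holds for every $\la$ and every $\mu$ which is $C$-dominant and $C$-regular for $\la$.
\begin{enumerate}[\rm (a)]
\item The map $\RH^j_\la(V_\mu)\to\RH^j_\la(V)$ is an isomorphism for $j\ge1$.
\item Let $\mu^+=\mu+\eps\sum_{\al\in\Delta}\al$ with $\eps>0$ small.
Then $\RH^j_\la(V_\mu)\to\RH^j_\la(V_{\mu^+})$ is an isomorphism for $j\ge 0$.
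\end{enumerate}
\end{proposition}

\prf
Consider a step from $\mu$ to $\mu'=\mu+T\al$ to which both Proposition \ref{seq} and Lemma \ref{levi} apply.
Then
$$
\RH^j_\la(V_{\mu'})\ \cong\ \RH^j_\la(V_\mu)\oplus\bigoplus_{P\in\CP_\al}\RH^j_\la(U^P_{\mu,\mu'}).
$$
So the step does not change $\RH^j_\la$ for $j\ge1$, nor for $j=0$ if it crosses no wall.
This gives (b) for large $C$.

For (a), put $T_1=2wC_1+1$ and fix a dominant weight $\delta$ with $\delta(H_\beta)>2T_1$ for all $\beta$.
Put $\mu_0=\mu$.
For $n\ge1$ choose a $C_1$-regular weight $\mu_n$ whose coordinates differ from those of $\mu+n\delta$ by less than $T_1$.
Pass from $\mu_n$ to $\mu_{n+1}$ by increasing one coordinate at a time.
All weights on this path are $C_1$-regular.
The lengths $T$ of the steps, and the distance of the path from the ray $\mu+\R_{\ge0}\delta$, are bounded independently of $\la$ and $\mu$.
So if $C$ is large, Proposition \ref{seq} and Lemma \ref{levi} apply to every step.
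As $V=\bigcup_nV_{\mu_n}$, the claim follows.
\qed

We fix this $C$, and call $\mu$ \emph{good} for $\la$ if it is $C$-dominant and $C$-regular for $\la$.
By Proposition \ref{cross} (a), part (b) of the theorem follows from part (a).

\subsection{Variation of the character}

Choose generators $z_1,\dots,z_r$ of $Z$ such that $z_1$ is the Casimir element.
Then $Z$ is a quotient of $R$, and its characters form a closed algebraic subset $\hat Z$ of $\C^r$.
For an irreducible representation $\tau$ of $K$, an upper index $\tau$ denotes the isotypic part.

Let $\CB_\mu$ be the Banach space of all continuous equivariant $f:G\to E$ for which $\sup_g|f(g)|_g/w_\mu(g)$ is finite and right translation is continuous in this norm.
By (\ref{lip}), an element $y\in G$ acts on $\CB_\mu$ with norm at most $\|y\|^{c+|\mu|}$.
The space of smooth $K$-finite vectors is $V_\mu$.
Put
$$
\textstyle B^j_\mu=\{v\in\CB_\mu\otimes\bigwedge^j\C^r:\ d(0)v\in\CB_\mu\otimes\bigwedge^{j+1}\C^r\},
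$$
where derivatives are taken in the sense of distributions.
We give this space the graph norm.
With the Koszul differentials $d(\la)$, we get a Banach family $B_\mu$.
The group $G$ acts on it continuously, with the same bound.

\begin{lemma}\label{fred}
\begin{enumerate}[\rm (a)]
\item For every $\la\in\C^r$, the inclusion $\CK(\la,V_\mu^\tau)\to B^\tau_\mu(\la)$ is a homotopy equivalence.
\item If $\mu$ is good for $\la\in\hat Z$, these complexes have finite dimensional cohomology.
\end{enumerate}
\end{lemma}

\prf
(a) On the $K$-type $\tau$, the Casimir element differs from the left invariant Laplacian of $G$ by a constant.
The heat kernel of $G$ is invariant under conjugation by $K$, and it is integrable against every power of $\|y\|$, as are its derivatives \cite[Chapter III]{Rob}.
So convolution defines a strongly continuous semigroup $e^{tz_1}$ on $\CB_\mu^\tau$.
For $t>0$ it maps $\CB_\mu^\tau$ continuously to the Fr\'echet space $V_\mu^\tau$.
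It acts on both complexes and commutes with $d(\la)$.

Let $\iota$ be the contraction with the first coordinate, so that $d(\la)\iota+\iota d(\la)=z_1-\la_1$.
Put $\kappa=\iota\int_0^1e^{t(z_1-\la_1)}\,dt$.
Then
$$
d(\la)\kappa+\kappa\, d(\la)=e^{z_1-\la_1}-1.
$$
This identity shows that $\kappa$ preserves $B_\mu^\tau$.
It also preserves $\CK(V_\mu^\tau)$.
Hence $e^{z_1-\la_1}$ is a homotopy inverse of the inclusion.

(b) This is the finiteness argument of Cartan, Serre and Schwartz.
By (a), Proposition \ref{cross} (b) and (L2), the composition
$$
\phi:\ B_\mu^\tau(\la)\ \stackrel{e^{z_1-\la_1}}{\longrightarrow}\ \CK(\la,V_\mu^\tau)\ \longrightarrow\ B^\tau_{\mu^+}(\la)
$$
is a quasi-isomorphism.
By (R1) and (R3), the quotient $w_\mu/w_{\mu^+}$ vanishes at infinity on $\Ga\bs G$.
So $\phi$ is compact by the Arzel\`a-Ascoli theorem.
The map $(y,b)\mapsto\phi(y)+d(\la)b$, where $y$ is a cocycle, is a surjection onto the cocycles of $B^\tau_{\mu^+}(\la)$.
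A compact perturbation of a surjection of Banach spaces has an image of finite codimension.
So the coboundaries have finite codimension in the cocycles.
\qed

Let $\h$ be a Cartan subalgebra stable under the Cartan involution.
The Harish-Chandra isomorphism identifies $\hat Z$ with the quotient of $\h_\C^*$ by the Weyl group.
We take real parts with respect to $i(\h\cap\k)+(\h\cap\p)$.
So $|\Re\la|$ is defined for $\la\in\hat Z$.

\begin{lemma}\label{tube}
For every $\tau$ there is $R_\tau$ such that $V^\tau$ is $\la$-acyclic whenever $|\Re\la|>R_\tau$.
\end{lemma}

\prf
There is a bounded subset of $\a^*$ which contains a good weight $\mu$ for every $\la$.
Suppose that $V^\tau$ is not $\la$-acyclic.
By Proposition \ref{cross} (a) and (L2), some $\RH^j(\CK(\la,V_\mu^\tau))$ is non-zero.

Consider the cocycles of $B_\mu(\la)$ in degree $j$, modulo the closure of the coboundaries.
This is a Banach representation on which $y\in G$ has norm at most $\|y\|^b$, where $b$ is independent of $\la$.
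By Lemma \ref{fred}, the coboundaries of each $K$-type have finite codimension in the cocycles, and so they are closed.
Hence the representation is admissible, with $(\g,K)$-module $\RH^j(\CK(\la,V_\mu))$.
On this module $Z$ acts by $\la$.
So there is an irreducible admissible representation $\pi$ with infinitesimal character $\la$ which contains $\tau$ and whose $K$-finite matrix coefficients are $O(\|y\|^b)$.

These two properties bound $\Re\la$.
Indeed, by \cite[Chapter IV]{BW}, $\pi$ is the Langlands quotient of a representation induced from $\sigma\otimes e^\nu$ on a real parabolic subgroup $P'$, with $\sigma$ tempered and $\Re\nu$ in the open positive chamber.
Some matrix coefficient of $\pi$ is asymptotic to a non-zero multiple of $e^{(\nu-\rho_{P'})(H)}$ as $H$ tends to infinity along a ray in the open chamber.
Hence $|\Re\nu|\le b+|\rho_{P'}|$.
Further, $\sigma$ is a summand of a representation unitarily induced from a discrete series representation.
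By Frobenius reciprocity, the latter contains a constituent of the restriction of $\tau$.
This leaves finitely many discrete series representations \cite{HC}.
So the real part of the infinitesimal character of $\sigma$ is bounded as well.
\qed

\noindent{\bf Proof of Theorem \ref{van}: }
Fix $\tau$, and let $Y\subset\hat Z$ be the set of all $\la$ for which $V^\tau$ is not $\la$-acyclic.
We have to show that $Y$ is empty.

Let $\la_0\in\hat Z$.
The sets $\Xi(\la)$ are uniformly bounded for $\la$ near $\la_0$, so there is a weight $\mu$ which is good for all these $\la$.
By Proposition \ref{cross} (a), we may replace $V^\tau$ by $V_\mu^\tau$ in the definition of $Y$ near $\la_0$.
By Lemma \ref{fred}, Proposition \ref{analytic} applies.
We conclude that $Y$ is a closed analytic subset of $\C^r$ without isolated points.

Let $Y'$ be an irreducible component of the inverse image of $Y$ in $\h_\C^*$.
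By Lemma \ref{tube}, the real part is bounded on $Y'$.
So the holomorphic function $\zeta\mapsto e^{\langle\zeta,\zeta\rangle}$, whose modulus is
$$
\exp\big(|\Re\zeta|^2-|\operatorname{Im}\zeta|^2\big),
$$
vanishes at infinity on $Y'$.
Its modulus therefore attains a maximum, and it is constant on $Y'$.
Hence $Y'$ is compact, and a compact irreducible analytic subset of a vector space is a point.
So $Y$ is discrete.
Having no isolated points, it is empty.
\qed

\section{The Borel conjecture}\label{sec:borel}

Let $E$ be a representation of $\Ga$ of polynomial growth and $F$ a finite dimensional representation of $G$.
Let $C^\infty(\Ga,E)$ be the space of all smooth, $K$-finite, equivariant functions $G\to E$.
By de Rham's theorem \cite[Chapter VII]{BW},
$$
\RH^p(\Ga,E\otimes F)\ \cong\ \RH^p_{\g,K}(C^\infty(\Ga,E)\otimes F).
$$

We use the Borel-Serre compactification of $\Ga\bs G$, see \cite{BJ}.
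It is a compact manifold with corners, whose boundary faces are locally given by $e^{-\beta(H_Q)}=0$.
For a factor of real rank one there is one face for each cusp.
The flat bundle defined by $E$ extends to it.
Let $\delta$ be the distance to the boundary in a smooth metric.
On a Siegel set, $1/\delta$ and $\|g\|$ are bounded by powers of each other, up to constants.
The left invariant Riemannian metric and the metric $h$ differ from metrics which are smooth up to the boundary by at most powers of $\delta$.

The next lemma is Borel's regularization theorem \cite{Borel83}, adapted to our coefficients.

\begin{lemma}[Regularization]\label{reg}
The inclusion $V(\Ga,E)\otimes F\to C^\infty(\Ga,E)\otimes F$ induces an isomorphism in $(\g,K)$-cohomology.
\end{lemma}

\prf
Multiplying the $F$-component of $f(g)$ by $g^{-1}$ identifies $V(\Ga,E\otimes F)$ with $V(\Ga,E)\otimes F$, and likewise for $C^\infty$.
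So we may assume $F=\C$.
Let $\Omega$ be the complex of smooth forms on $\Ga\bs G$ with values in the flat bundle.
Let $\Omega_{\rm mg}$ consist of all $\omega$ such that $\omega$ and $d\omega$ are bounded by a power of $1/\delta$.
Let $\Omega_{\rm umg}$ consist of the forms whose coefficients in a left invariant frame have uniform moderate growth.

Let $\psi_t$ be the flow of a smooth vector field on the compactification which points inward along every face.
Then $\psi_1^*$ maps $\Omega$ to $\Omega_{\rm mg}$.
The usual homotopy between $\psi_1^*$ and the identity preserves $\Omega_{\rm mg}$, because $\delta\circ\psi_t\gg\delta$ for $0\le t\le1$.

Next let $\varphi$ be a test function on $\g$ with small support and integral one, and let $r_y$ be the right translation by $y$.
The operator $\int\varphi(X)\,r^*_{\exp X}\,dX$ maps $\Omega_{\rm mg}$ to $\Omega_{\rm umg}$.
It is homotopic to the identity via
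$$
\int_\g\varphi(X)\int_0^1\iota_X\,r^*_{\exp tX}\,dt\,dX,
$$
which preserves both complexes.
So $\Omega_{\rm umg}\subset\Omega$ is a quasi-isomorphism.

The cohomology of either complex is computed by the forms invariant under the identity component of $K$, and the same holds for the $K$-finite subcomplexes.
So $W=C^\infty(\Ga,E)/V(\Ga,E)$ satisfies $\RH^\bullet(\g,W)=0$.
In the Hochschild-Serre spectral sequence
$$
\RH^p(\g,\k,W)\otimes\RH^q(\k)\ \Rightarrow\ \RH^{p+q}(\g,W),
$$
the first non-zero $\RH^p(\g,\k,W)$ would survive.
Hence there is none, and $\RH^\bullet_{\g,K}(W)=0$.
\qed

\begin{theorem}\label{borel}
Let $\Ga$ be any lattice in a connected semisimple Lie group $G$ with finite center, or let $(G,\Ga)$ be any standard pair.
Let $E$ be a finite dimensional representation of $\Ga$ of polynomial growth, and $F$ a finite dimensional representation of $G$.
Then the inclusion $\CA(\Ga,E)\subset C^\infty(\Ga,E)$ induces isomorphisms
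$$
\RH^p_{\g,K}(\CA(\Ga,E)\otimes F)\ \cong\ \RH^p(\Ga,E\otimes F),\qquad p\ge0.
$$
\end{theorem}

\prf
First let $(G,\Ga)$ be standard, and put $W=V/\CA(\Ga,E)$.
By Lemma \ref{reg} we have to show that the groups $T^p(W)=\RH^p_{\g,K}(W\otimes F)$ vanish.
By (\ref{A}), (L1) and Theorem \ref{van}, we have $\RH_\la^\bullet(W)=0$ for all $\la$.
So for every $\la$ the Koszul complex
$$
0\to W\to\CK^1(W)\to\dots\to\CK^r(W)\to0
$$
is an exact sequence of $(\g,K)$-modules, each a sum of copies of $W$.

Suppose that $p$ is minimal with $T^p(W)\ne0$.
Splitting the Koszul complex into short exact sequences, we see that $T^{p-1}(\CK^1(W)/W)=0$.
So $T^p(W)\to T^p(\CK^1(W))$ is injective.
This means that $T^p(W)$ has no $Z$-eigenvector with eigenvalue $\la$.
But by Wigner's lemma \cite[I.4.1]{BW}, $T^p(W)$ is killed by the annihilator of $F^*$ in $Z$, which has finite codimension.
So it has an eigenvector for some $\la$, a contradiction.

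It remains to allow compact factors.
After a finite covering we have $G=G'\times G''$, where $G''$ is compact and $G'$ has no compact factors.
The projection $\Ga'$ of $\Ga$ to $G'$ is a lattice, and $\Ga\cap G''$ is finite.
By the Peter-Weyl theorem,
$$
V(\Ga,E)=\bigoplus_\sigma V\big(\Ga',(E\otimes\sigma^*)^{\Ga\cap G''}\big)\otimes\sigma,
$$
where $\sigma$ runs over the irreducible representations of $G''$.
The same holds for $\CA$ and $C^\infty$.
The coefficients on the right have polynomial growth, and the pair $(G',\Ga')$ is standard.
So the theorem for $(G,\Ga)$ follows, and so does Theorem \ref{van} (a).
\qed

{\bf Remark.}
Polynomial growth cannot be omitted.
Let $\Ga$ be a torsion-free lattice in ${\rm PSL}_2(\R)$ with at least two cusps.
It has a character $\chi$ with $|\chi(u)|\ne1$ for some parabolic element $u$.
Since $\|u^n\|$ grows polynomially in $|n|$, the relation $f(u^ng)=\chi(u)^nf(g)$ forces $\CA(\Ga,\chi)=0$.
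But $\Ga$ is free of rank at least two, so $\RH^1(\Ga,\chi)\ne0$.

\begin{theorem}\label{exact}
Let $(G,\Ga)$ be as in Theorem \ref{borel}, and let $0\to E'\to E\to E''\to0$ be an exact sequence of representations of polynomial growth.
Then
$$
0\to\CA(\Ga,E')\to\CA(\Ga,E)\to\CA(\Ga,E'')\to0
$$
is exact.
\end{theorem}

\prf
By Lemma \ref{metric} and the reduction just made, the corresponding sequence of the spaces $V$ is exact.
Apply $\RH_\la^0$, use $\RH^1_\la(V(\Ga,E'))=0$, and sum over $\la$.
\qed

\subsection{Higher order forms}

Let $\Sigma$ be a normal subgroup of $\Ga$.
Let $I$ and $I_\Sigma$ be the augmentation ideals of $\C[\Ga]$ and $\C[\Sigma]$, and put $J_q=I^q+\C[\Ga]I_\Sigma$.
The higher order cohomology of a $\Ga$-module $W$ is, by \cite{D1},
$$
\RH^p_q(\Ga,\Sigma,W)=\Ext^p_{\C[\Ga]}(\C[\Ga]/J_q,W).
$$
Let $\CA(G)$ be the space of all $K$-finite, $Z$-finite functions of moderate growth on $G$, on which $\Ga$ acts by left translation.
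The space of \emph{automorphic forms of order $q$} is
$$
\CA_q=\RH^0_q(\Ga,\Sigma,\CA(G))=\{f\in\CA(G):J_qf=0\}.
$$
For torsion-free arithmetic groups, part (a) of the next theorem is Conjecture 4.1 of \cite{D2}.

\begin{theorem}\label{higher}
Let $(G,\Ga)$ and $F$ be as in Theorem \ref{borel}.
Let $\Sigma$ be any normal subgroup of $\Ga$, and let $q\ge1$.
\begin{enumerate}[\rm (a)]
\item The inclusion $\CA(G)\subset C^\infty(G)$ induces isomorphisms
$$
\RH^p_{\g,K}(\CA_q\otimes F)\ \cong\ \RH^p_{\g,K}\big(\RH_q^0(\Ga,\Sigma,C^\infty(G))\otimes F\big)\ \cong\ \RH^p_q(\Ga,\Sigma,F).
$$
\item The order lowering map $f\mapsto(m\mapsto mf)$ gives an exact sequence
$$
0\to\CA_q\to\CA_{q+1}\to\Hom_\C(J_q/J_{q+1},\CA_1)\to0.
$$
\end{enumerate}
\end{theorem}

\prf
As $\Ga$ is finitely generated, $E_q=(\C[\Ga]/J_q)^*$ is finite dimensional.
For every $\Ga$-module $W$ we have
$$
\RH^p_q(\Ga,\Sigma,W)=\RH^p(\Ga,E_q\otimes W).
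$$
In particular, $\CA_q=\CA(\Ga,E_q)$, and $C^\infty(\Ga,E_q)$ is the $K$-finite part of $\RH_q^0(\Ga,\Sigma,C^\infty(G))$.

We show that $E_q$ has polynomial growth.
The action is unipotent, so the operator norm of $\ga$ is at most polynomial in its word length.
To bound the word length we may assume that $G$ is connected and $(G,\Ga)$ is standard.
Join $1$ to $\ga$ by a path in $G$ of length $O(1+\log\|\ga\|)$.
Its image in $\Ga\bs G$ is a loop on which $1/\delta$ is at most polynomial in $\|\ga\|$.
So the length of this loop in a smooth metric on the compactification is at most polynomial in $\|\ga\|$.
Since the compactification is compact, the same holds for the word length.

Now (a) is Theorem \ref{borel} for $E=E_q$.
Part (b) is Theorem \ref{exact} for the sequence
$$
0\to E_q\to E_{q+1}\to(J_q/J_{q+1})^*\to0,
$$
in which $\Ga$ acts trivially on the last term.
\qed

Thus the spaces of higher order automorphic forms are as large as the group ring permits.
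For Fuchsian groups, a statement of this kind is proved in \cite{BD} for eigenfunctions which may grow exponentially.
Here the growth is moderate, and generalized eigenfunctions are allowed.
Since $E_q$ is an iterated extension of trivial modules, Theorem \ref{higher} uses Theorem \ref{van} only for $E=\C$.
For congruence subgroups, that case is Franke's acyclicity theorem \cite[Theorem 16]{Franke}.

\medskip
{\bf Remark.}
In the setting of \cite{D2}, Theorem \ref{van} also gives $\RH^1(\Ga,\CA(G))=0$.
Indeed, the values of a cocycle involve finitely many $K$-types and are killed by an ideal $J\subset Z$ of finite codimension.
By \cite[Proposition 3.2 (a)]{D2}, the cocycle is $\ga\mapsto\ga f-f$ for some $f$ of uniform moderate growth, which we may take to be $K$-finite.
Then $z\mapsto zf$ is a homomorphism $J\to V(\Ga,\C)$.
As all $\RH_\la^1(V(\Ga,\C))$ vanish, it agrees on some power of $J$ with $z\mapsto zv$ for some $v\in V(\Ga,\C)$.
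So the cocycle is the coboundary of $f-v\in\CA(G)$.
This corrects part (b) of the quoted proposition, which asserts non-vanishing when $\Hom(\Ga,\C)\ne0$.
The function constructed there is not invariant, but it is the sum of an invariant function and an element of $\CA(G)$.

\end{document}
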